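\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rd}{RapDec}
\DeclareMathOperator{\supp}{supp}

\title[Convergence with an arbitrary potential]{Sharp pointwise convergence for Schr\"odinger equations with arbitrary potentials in dimensions up to three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how much regularity guarantees almost everywhere convergence of the Schr\"odinger flow for every locally bounded potential, every open subset of $\R^n$ and every self-adjoint boundary condition. The critical exponents for $n=1,2,3$ are $\frac12$, $\frac23$ and $\frac{23}{30}$. The proof uses polynomial partitioning, decoupling, the multilinear Kakeya inequality and inverse spectral theory.
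\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$ be open, let $V\in L^\infty_{\rm loc}(\Omega)$ be real, and let $H$ be any self-adjoint extension in $L^2(\Omega)$ of $-\Delta+V$ on $C_c^\infty(\Omega)$. The function $u=e^{-itH}f$ solves
$$
i\partial_tu=-\Delta u+Vu,\qquad u(\cdot,0)=f .
$$
We measure the regularity of $f$ in the space $\cH^s$ with norm $\|(1+|H|)^{s/2}f\|_2$. For $0\le s\le2$ it contains the functions of $H^s(\R^n)$ with compact support in $\Omega$. Carleson's problem for $H$ asks for which $s$ one has $e^{-itH}f\to f$ almost everywhere as $t\to0$, for all $f\in\cH^s$.

For the free Laplacian on $\R^n$ the critical exponent is $\frac n{2(n+1)}$ \cite{Ca80,DK82,Bo16,DGL17,DZ19}, and the endpoint for $n\ge2$ is treated in the recent preprints \cite{OAI}. For general $H$, Cowling \cite{Co83} showed that $s>1$ suffices. Better exponents have been obtained under assumptions on the behavior of $H$ at infinity. Local smoothing gives $s>\frac12$ for decaying potentials \cite{BD91,RV93}. The harmonic oscillator has the same exponent as the free equation \cite{ST10}, and so do some classes of potentials on the line \cite{Ch19}. For regular potentials comparable to $|x|^m$, $m>2$, the smoothing estimate of Yajima and Zhang \cite{YZ04} gives $s>1-\frac1m$, which tends to Cowling's condition as $m$ grows. In the related setting of closed manifolds, Wang and Zhang \cite{WZ19} obtained $s>\frac34$ for $n=2$ and $s>\frac9{10}$ for $n=3$.

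We find the sharp exponent, up to the endpoint, when $n\le3$ and nothing further is assumed about $H$. Let
\begin{equation}\label{eq:exponents}
p_1=4,\qquad p_2=3,\qquad p_3=\frac{30}{11},\qquad s_n=\frac n2-\frac{n-1}{p_n}.
\end{equation}

\begin{table}[h!]
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c|c|c|c|}
\hline
$n$ & Free equation & General $H$, \cite{Co83} & General $H$, sharp value $s_n$\\ \hline
$1$ & $1/4$ & $1$ & $1/2$\\ \hline
$2$ & $1/3$ & $1$ & $2/3$\\ \hline
$3$ & $3/8$ & $1$ & $23/30$\\ \hline
\end{tabular}
\medskip
\caption{Exponents above which convergence holds.}
\end{table}

\begin{thm}\label{thm:suff}
Let $n\le3$ and $s>s_n$, and let $\Omega$, $V$, $H$ be as above. For $f\in\cH^s$, the solution has a representative that is continuous in $t$ for almost every $x$, and
\begin{equation}\label{eq:suff}
\Big\|\sup_{0\le t\le1}|e^{-itH}f|\Big\|_{L^{p_n}(\Omega')}\le C\|f\|_{\cH^s}
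\end{equation}
for each compact $\Omega'\subset\Omega$, with $C$ independent of $f$. In particular, $e^{-itH}f\to f$ almost everywhere.
\end{thm}

This applies, for example, to the Dirichlet and Neumann Laplacians of an arbitrary open set, and to confining potentials with any rate of growth.

\begin{thm}\label{thm:nec}
Let $n\le3$. There are a real $V\in C^\infty(\R^n)$ and positive times $t_l\to0$ with the following properties. The operator $H=-\Delta+V$ is nonnegative and essentially self-adjoint on $C_c^\infty(\R^n)$. For every $s<s_n$ there is $f\in\cH^s$ such that
$$
\limsup_{l\to\infty}|e^{-it_lH}f(x)|=\infty
$$
on a set of positive measure.
\end{thm}

We do not decide the endpoint $s=s_n$ or the dimensions $n\ge4$. The potential in Theorem \ref{thm:nec} may change sign, and we make no claim of sharpness within smaller classes such as Dirichlet Laplacians.

\subsection{The Euclidean estimate}
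For $n=1$, Theorem \ref{thm:suff} also follows from Sobolev embedding. For $n=2$, it is a short consequence of the theorem of Du, Guth and Li \cite{DGL17}. For $n=3$ we need the following estimate.

\begin{thm}\label{thm:euclid}
Let $n=3$. If $\hat g$ is supported in the unit ball, then
\begin{equation}\label{eq:euclid}
\Big\|\sup_{0<t\le R}|e^{it\Delta}g|\Big\|_{L^{p_n}(B^n(0,R))}\lessapprox\|g\|_2 .
\end{equation}
\end{thm}

The cases $n=1$ and $n=2$ of \eqref{eq:euclid} are in \cite{KPV91} and \cite{DGL17}. For $n=3$, Du, Kim, Wang and Zhang \cite{DKWZ20} showed that $\frac{30}{11}$ cannot be lowered. Du and Li \cite{DL24} proved the estimate with $\frac{96}{35}$ in place of $\frac{30}{11}$, which would give $s>\frac{37}{48}$ in Theorem \ref{thm:suff}.

\subsection{Sketch of the proofs}
Away from the boundary, a solution of frequency $\lambda$ behaves like a free one for time $\lambda^{-1}$. As in \cite{BGT04}, we add up estimates over $\lambda$ intervals of this length. With \eqref{eq:euclid} this gives Theorem \ref{thm:suff}.

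For Theorem \ref{thm:euclid} we prove a broad $L^{12/5}$ estimate for wave packets tangent to a hypersurface. We split the weight into layers, so that in each layer all tubes have mass at most $\omega$, while few tubes cover the layer when $\omega$ is large. In the broad norm we may use wave packets transverse to the covering tubes. We then iterate decoupling in the manner of Du and Zhang \cite{DZ19}, and the covering tubes serve as one of the three families in the trilinear Kakeya inequality. Inserted into the polynomial partitioning argument of \cite{DL24}, the estimate gives the exponent $\frac{30}{11}$.

For Theorem \ref{thm:nec} we need a potential that returns an extremal wave for \eqref{eq:euclid} to a fixed cube almost $\lambda$ times, each time at a new position. This amounts to prescribing about $\lambda$ eigenvalues in each coordinate while keeping the potential zero near the origin, which the Gel'fand--Levitan theorem allows.

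\subsection{Organization of the paper}
Section \ref{sec:prelim} collects the tools. Section \ref{sec:weighted} contains the broad estimate, and Section \ref{sec:poly} deduces Theorem \ref{thm:euclid}. Theorems \ref{thm:suff} and \ref{thm:nec} are proved in Sections \ref{sec:suff} and \ref{sec:nec}. The last section is independent of the others.

\subsection{List of notation}
The relation $X\lesssim Y$ means $X\le CY$, and $X\sim Y$ means $X\lesssim Y\lesssim X$. The relation $X\lessapprox Y$ allows a factor $C_\eps R^\eps$ for each $\eps>0$, where $R$ is the large parameter in use. A quantity is $\rd(R)$ if it is $O_M(R^{-M})$ for all $M$. We write $B_R=B^4(0,R)$, and $\|\nu\|$ is the total mass of a measure $\nu$.

\section{Preliminaries}\label{sec:prelim}

In Sections \ref{sec:prelim}--\ref{sec:poly} we work in $\R^3\times\R$, with
$$
Ef(x,t)=\int_{\R^3}e^{i(x\cdot\xi+t|\xi|^2)}f(\xi)\,d\xi,\qquad G(\xi)=(-2\xi,1).
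$$

\subsection{Wave packets}\label{sec:wp}
Fix a small $\delta>0$ and put $K=R^\delta$. Let $f$ be supported in the unit ball, with $\|f\|_2=1$. By \cite[Section 3]{Gu18}, on $B_{2R}$ we have $Ef=\sum_{T\in\T}Ef_T+\rd(R)$, where $\#\T\le R^{O(1)}$ and $\sum_T\|f_T\|_2^2\lesssim1$. The index $T$ is a tube
\begin{equation}\label{eq:tube}
T=\{(x,t):|t|\le2R,\ |x-x_T+2t\xi_T|\le KR^{1/2}\},\qquad\xi_T\in[-1,1]^3,
\end{equation}
and $\frac12T$ denotes the same tube with half the radius. The following hold.
\begin{itemize}
\item[(W1)] $f_T$ is supported in $B(\xi_T,CR^{-1/2})$, and $\|f_T\|_2\lesssim1$.
\item[(W2)] $|Ef_T|=\rd(K)$ on $\{|t|\le2R\}\setminus\frac12T$.
\item[(W3)] The points $\xi_T$ lie in an $R^{-1/2}$-separated set, and the tubes with a given $\xi_T$ overlap $O(K^3)$ times.
\end{itemize}

\subsection{Tangency to a hypersurface}
Let $Z\subset\R^4$ be the zero set of a polynomial whose gradient does not vanish on $Z$, and let $N\ge K$. We write $T\in\T_Z(N)$ if $T\cap B_R$ lies within $NR^{1/2}$ of $Z$, and $G(\xi_T)$ makes an angle at most $NR^{-1/2}$ with the tangent space of $Z$ at each point of $Z\cap B_{2R}$ within $2NR^{1/2}$ of $T\cap B_R$. We call $f$ \emph{$N$-tangent} to $Z$ if its other wave packets have total norm $\rd(R)\|f\|_2$.

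Suppose that $R\ge N^6$. A family $\T\subset\T_Z(N)$ then has the following property at every $z\in B_R$.
\begin{itemize}
\item[(P)] The set $\{\xi_T:T\in\T,\ z\in T\}$ lies within $CNR^{-1/2}$ of an affine plane in $\R^3$.
\end{itemize}
To see this, use the tangent space at one point of $Z$ within $NR^{1/2}$ of $z$.

\subsection{Weighted broad norm}
We call a measure $\mu$ on $B_R$ \emph{three-dimensional} if $\mu(B(z,r))\le r^3$ for all $z$ and $r$. Fix a large constant $K_0$. Divide the frequencies into caps $\sigma$ of radius $K_0^{-1}$, and let $f_\sigma$ be the sum of the $f_T$ with $\xi_T\in\sigma$. Cover $B_R$ by boundedly overlapping balls $b$ of radius $K_0^2$ centered in $B_R$. The weighted form of Guth's broad norm \cite{Gu18,DL24} is
$$
\|Ef\|_{BL^p_A(\mu)}^p=\sum_b\ \min_{\ell_1,\dots,\ell_A}\ \max_{\sigma}\int_b|Ef_\sigma|^p\,d\mu .
$$
Here the $\ell_a$ are lines, and $\sigma$ runs over the caps for which all vectors of $G(\sigma)$ make an angle greater than $K_0^{-1}$ with every $\ell_a$. This quantity decreases in $A$. Constants below may depend on $K_0$ and $\delta$.

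\subsection{Decoupling and multilinear Kakeya}
Partition $[-1,1]^3$ by a grid of cubes $\tau$ of side $2/K$, with centers $\xi_\tau$. Let $\T_\tau=\{T:\xi_T\in\tau\}$ and $f_\tau=\sum_{T\in\T_\tau}f_T$. The letter $B$ without arguments denotes a cube of a fixed grid of side $K^2$ in $\R^4$. Put $q_k=2(k+2)/k$, so that $q_1=6$ and $q_2=4$.

\begin{thm}[Bourgain--Demeter \cite{BD15}; see \cite{Gu18,DZ19} for this form]\label{thm:dec}
Let $k\in\{1,2\}$, and let $\mathcal S$ be a set of cubes $\tau$ within $O(1/K)$ of an affine $k$-plane. For every $\eps>0$,
$$
\Big\|\sum_{\tau\in\mathcal S}Ef_\tau\Big\|_{L^{q_k}(3B)}^2\le C_\eps K^\eps\sum_{\tau\in\mathcal S}\|Ef_\tau\|_{L^{q_k}(K^\eps B)}^2+\rd(K).
$$
\end{thm}

\begin{thm}[Guth \cite{Gu10}, Carbery--Valdimarsson \cite{CV13}]\label{thm:kakeya}
Let $\mathbb U_1,\mathbb U_2,\mathbb U_3$ be finite families of $r$-neighborhoods $U$ of lines in $\R^4$, with unit directions $e_U$ and weights $a_U\ge0$. Then
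$$
\int_{\R^4}\Big(\sum_{U_j\in\mathbb U_j}|e_{U_1}\wedge e_{U_2}\wedge e_{U_3}|\prod_{j=1}^3a_{U_j}1_{U_j}\Big)^{1/2}\lesssim r^4\prod_{j=1}^3\Big(\sum_{U\in\mathbb U_j}a_U\Big)^{1/2}.
$$
\end{thm}

\section{Weighted Estimates for Tangent Wave Packets}\label{sec:weighted}

\begin{prop}\label{prop:broad}
Let $N\ge R^\delta$, let $f$ be $N$-tangent to $Z$, and let $\mu$ be three-dimensional. For every $A\ge1$,
$$
\|Ef\|_{BL_A^{12/5}(\mu)}\lessapprox N^{C}R^{1/8}\|f\|_2,
$$
where the exponent $C$ is absolute.
\end{prop}

\subsection{The setup}
In the next three lemmas $K\le N$ are fixed and large, while $R$ varies in a range $N^6\le R\le K^{O(1)}$. We consider $f=\sum_{T\in\T}f_T$, where $\#\T\le K^{O(1)}$ and \eqref{eq:tube} and (W1)--(W3) hold, and we put $\mathcal E(f)=\sum_T\|f_T\|_2^2$. We also consider a measure $\nu$ on $\{|t|\le R\}$ whose mass and diameter of support are at most $K^{O(1)}$. The pair $(f,\nu)$ is \emph{admissible at scale $R$} if in addition (P) holds at every point of $\supp\nu$. Admissibility is preserved when we remove tubes or decrease $\nu$.

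Implicit constants may depend on the exponents written $O(1)$ here, but the exponent in $N^C$ or $K^C$ is always absolute. We omit additive terms $\rd(K)$. Each induction passes from $R$ to $R/K^2$, so it has a bounded number of steps, and a factor $C_\eps K^\eps$ in each step is harmless.

For $k=1,2$ define
$$
S_k(f,\nu)=\sum_B\nu(B)^{\frac2{k+2}}\|Ef\|_{L^{q_k}((k+1)B)}^2 .
$$
Given $\tau$, set
$$
A_\tau(x,t)=\Big(\frac{x+2t\xi_\tau}K,\frac t{K^2}\Big),\qquad\tilde f_\tau(\eta)=K^{-3/2}f_\tau(\xi_\tau+\eta/K),\qquad\tilde\nu_\tau=(A_\tau)_*\nu .
$$
Then $|Ef_\tau|=K^{-3/2}|E\tilde f_\tau|\circ A_\tau$. The tubes $A_\tau T$, $T\in\T_\tau$, have the form \eqref{eq:tube} at scale $R/K^2$, with frequencies $K(\xi_T-\xi_\tau)$. Hence, if $R>N^8$, the pair $(\tilde f_\tau,\tilde\nu_\tau)$ is admissible at scale $R/K^2$. The norms of the wave packets do not change.

\begin{lem}\label{lem:narrow}
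Let $k\in\{1,2\}$. For each $B$, let $\mathcal S(B)$ be a set of cubes $\tau$ within $O(1/K)$ of some $k$-plane. Then
$$
\sum_B\nu(B)^{\frac2{k+2}}\Big\|\sum_{\tau\in\mathcal S(B)}Ef_\tau\Big\|_{L^{q_k}((k+1)B)}^2\lessapprox K^{\frac{10}{q_k}-3}\sum_\tau S_k(\tilde f_\tau,\tilde\nu_\tau).
$$
\end{lem}

\begin{proof}
Apply Theorem \ref{thm:dec} and fix $\tau$. Write $q=q_k$, so that $\frac2{k+2}=1-\frac2q$. We have
$$
\nu(B)^{1-2/q}\le\sum_{B'}\nu(B\cap A_\tau^{-1}B')^{1-2/q},
$$
where $B'$ runs over the same grid. Since $\|A_\tau\|\lesssim1/K$, if $B$ meets $A_\tau^{-1}B'$ then $A_\tau(K^\eps B)\subset2B'$. The cubes $K^\eps B$ overlap $O(K^{4\eps})$ times. For each $B'$, H\"older's inequality gives
$$
\sum_B\nu(B\cap A_\tau^{-1}B')^{1-2/q}\|Ef_\tau\|_{L^q(K^\eps B)}^2\lesssim K^{4\eps}\,\tilde\nu_\tau(B')^{1-2/q}\|Ef_\tau\|_{L^q(A_\tau^{-1}(2B'))}^2 .
$$
As $\det A_\tau=K^{-5}$, the last squared norm is $K^{10/q-3}\|E\tilde f_\tau\|_{L^q(2B')}^2$. Sum in $B'$ and $\tau$.
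\end{proof}

\subsection{A refined $L^4$ estimate}
The next lemma is a weighted form of the refined Strichartz and refined decoupling estimates of \cite{DGLZ18,GIOW20,DORZ23}. We give the proof because we assume (P) only on $\supp\nu$.

\begin{lem}\label{lem:L4}
If $(f,\nu)$ is admissible at scale $R$, then
$$
S_2(f,\nu)\lessapprox N^CR^{-1/4}\sum_{T\in\T}\nu(T)^{1/2}\|f_T\|_2^2 .
$$
\end{lem}

\begin{proof}
If $\nu(B)>0$ and $\frac12T$ meets $3B$, then $B\subset T$. By (W2), only the tubes containing $B$ contribute on $3B$.

Suppose that $R\le N^8$. Each cube lies in at most $N^C$ tubes, each tube contains at most $N^C$ cubes, and $|Ef_T|\lesssim\|f_T\|_2$. The estimate follows.

Suppose that $R>N^8$. By (P) at a point of $B\cap\supp\nu$, the cubes $\tau$ that contribute on $3B$ lie within $O(1/K)$ of a plane. Lemma \ref{lem:narrow} gives
$$
S_2(f,\nu)\lessapprox K^{-1/2}\sum_\tau S_2(\tilde f_\tau,\tilde\nu_\tau).
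$$
We conclude by induction, since $\tilde\nu_\tau(A_\tau T)=\nu(T)$ and $K^{-1/2}(R/K^2)^{-1/4}=R^{-1/4}$.
\end{proof}

\subsection{Weights covered by transverse tubes}

\begin{lem}\label{lem:cover}
Let $(f,\nu)$ be admissible at scale $R$, and assume the following.
\begin{itemize}
\item[(a)] $\nu(B(z,r))\le\gamma r^3$ for all $z$ and all $r\ge1$.
\item[(b)] $\nu(T)\le\omega$ for all $T\in\T$.
\item[(c)] $\nu=\nu_1+\dots+\nu_L$, where $\nu_i$ is supported within $C_1R^{1/2}$ of a line $\ell_i$ and $\nu_i(B(z,R^{1/2}))\le\beta$ for all $z$. Each $\ell_i$ makes an angle at least $1/C_1$ with every $G(\xi_T)$, $T\in\T$.
\end{itemize}
Then, with a constant that may depend on $C_1$,
$$
S_1(f,\nu)\lessapprox N^C(\gamma^2\omega\beta L)^{1/6}\mathcal E(f).
$$
\end{lem}

\begin{proof}
By (a), $\nu(B)\lesssim\gamma K^6$. Together with Bernstein's inequality this gives
\begin{equation}\label{eq:6to4}
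\nu(B)^{2/3}\|Eg\|_{L^6(2B)}^2\lesssim K\gamma^{1/6}\nu(B)^{1/2}\|Eg\|_{L^4(3B)}^2
\end{equation}
for any partial sum $g$ of the wave packets. If $R\le N^8$, then $\nu(T)\lesssim N^C\min(\gamma,\omega,\beta L)$, and the lemma follows from \eqref{eq:6to4} and Lemma \ref{lem:L4}.

Let $R>N^8$. We use the broad--narrow division of Bourgain and Guth \cite{BG11}. Call $\tau$ \emph{significant} for $B$ if $\|Ef_\tau\|_{L^6(2B)}\ge K^{-4}\|Ef\|_{L^6(2B)}$. The other cubes together contribute at most half of $\|Ef\|_{L^6(2B)}$. Fix a large absolute constant $C_0$. Call $B$ \emph{narrow} if the centers of its significant cubes lie within $C_0/K$ of a line, and \emph{broad} otherwise.

\smallskip
\emph{Narrow cubes.} By Lemma \ref{lem:narrow}, their contribution is $\lessapprox K^{-4/3}\sum_\tau S_1(\tilde f_\tau,\tilde\nu_\tau)$. Fix $\tau$ with $\T_\tau\ne\emptyset$. We check the hypotheses at scale $\tilde R=R/K^2$.

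The preimage under $A_\tau$ of a ball of radius $r$ lies in a tube of radius $O(Kr)$ and length $O(K^2r)$ in the direction $G(\xi_\tau)$. Covering this tube by $O(K)$ balls of radius $Kr$ gives (a) with $CK^4\gamma$ in place of $\gamma$. Condition (b) is unchanged.

For $r=\tilde R^{1/2}$ the tube has radius $O(R^{1/2})$ and makes an angle at least $1/(2C_1)$ with $\ell_i$. Its intersection with $\supp\nu_i$ is therefore covered by $O_{C_1}(1)$ balls of radius $R^{1/2}$. So $\beta$ changes by a constant factor only. Next, $A_\tau(\supp\nu_i)$ lies within $O(C_1\tilde R^{1/2})$ of the line $A_\tau\ell_i$. If $(e',e_4)$ is a unit vector along $\ell_i$, then $|e'+2e_4\xi_\tau|\gtrsim1/C_1$, and $A_\tau\ell_i$ has direction $(e'+2e_4\xi_\tau,e_4/K)$. This direction is nearly horizontal, so it makes an angle $\gtrsim1$ with every rescaled tube. Thus (c) holds with the same $L$.

By induction, the narrow cubes contribute
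$$
\lessapprox K^{-4/3}N^C(K^8\gamma^2\omega\beta L)^{1/6}\sum_\tau\mathcal E(f_\tau)=N^C(\gamma^2\omega\beta L)^{1/6}\mathcal E(f).
$$

\smallskip
\emph{Broad cubes.} For a broad $B$, choose the two significant centers that are farthest apart, and a third at distance more than $C_0/K$ from the line through them. This gives significant cubes $\tau_1,\tau_2,\tau_3$ whose centers form a triangle with all altitudes at least $C_0/K$. There are $O(K^9)$ triples, so we may fix one and consider only the cubes $B$ associated with it.

We claim that for every unit vector $e\in\R^4$ there is a pair $j\ne j'$ such that
\begin{equation}\label{eq:wedge}
|G(\xi)\wedge G(\xi')\wedge e|\ge K^{-3}\qquad\text{for all }\xi\in\tau_j,\ \xi'\in\tau_{j'}.
\end{equation}
Let $\Lambda:\R^4\to\R^3$ be the linear map that sends $G(\xi)$ to the barycentric coordinates of the orthogonal projection of $\xi$ onto the plane of the triangle. Then $\|\Lambda\|\lesssim K$, and for $\xi\in\tau_j$ the vector $\Lambda G(\xi)$ is within $O(1/C_0)$ of the $j$th basis vector. Suppose that \eqref{eq:wedge} fails for the pair $1,2$. Since $|G(\xi)\wedge G(\xi')|\gtrsim1/K$, we can write
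$$
e=aG(\xi)+a'G(\xi')+O(K^{-2}),\qquad|a|+|a'|\gtrsim1 .
$$
It follows that $\Lambda e\ne0$ and that its third coordinate is at most $|\Lambda e|/10$ in absolute value. This cannot hold for all three coordinates, which proves the claim.

Assign to each $\ell_i$ a pair for which \eqref{eq:wedge} holds. This splits $\nu$ into three measures, and $\nu(B)^{1/2}$ is at most the sum of the three corresponding square roots. Let $\nu'$ be the measure belonging to the pair $1,2$. By significance, \eqref{eq:6to4} and symmetry, it is enough to prove
\begin{equation}\label{eq:broadgoal}
\sum_B\nu'(B)^{1/2}\min_{j=1,2}\|Ef_{\tau_j}\|_{L^4(3B)}^2\lessapprox N^C(\gamma\omega\beta L)^{1/6}\mathcal E(f).
\end{equation}

Let $g_j(B)$ be the sum of $\|f_T\|_2^2$ over the tubes $T\in\T_{\tau_j}$ that meet $B$. Let $\nu^{(1)}$ be the restriction of $\nu'$ to the cubes with $g_1(B)\le g_2(B)$, and let $\nu^{(2)}=\nu'-\nu^{(1)}$. By Lemma \ref{lem:L4} and the Cauchy--Schwarz inequality, the left side of \eqref{eq:broadgoal} is at most
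\begin{equation}\label{eq:Ij}
\sum_{j=1}^2S_2(f_{\tau_j},\nu^{(j)})\lessapprox N^CR^{-1/4}\mathcal E(f)^{1/2}\sum_{j=1}^2I_j^{1/2},\qquad I_j=\sum_{T\in\T_{\tau_j}}\nu^{(j)}(T)\|f_T\|_2^2 .
\end{equation}
By (b), $I_j\le\omega\mathcal E(f)$.

For a second bound, let $r=CC_1KR^{1/2}$. Let $h_j(z)$ be the sum of $\|f_T\|_2^2$ over the $T\in\T_{\tau_j}$ whose axis passes within $r$ of $z$. Let $h_0(z)$ count the indices $i$ for which $\ell_i$ is assigned to the pair $1,2$ and passes within $r$ of $z$. Then $g_j(B)\le h_j(z)$ whenever $z$ is within $R^{1/2}$ of $B$. By (a) and (c),
$$
\nu'(B(z,R^{1/2}))\le(\gamma R^{3/2})^{1/2}(\beta h_0(z))^{1/2}.
$$
Using Fubini's theorem, and then Theorem \ref{thm:kakeya} with \eqref{eq:wedge}, we obtain
\begin{align*}
I_j&\le\sum_B\nu'(B)\big(g_1(B)g_2(B)\big)^{1/2}\lesssim R^{-2}\int(h_1h_2)^{1/2}(z)\,\nu'(B(z,R^{1/2}))\,dz\\
&\le R^{-2}(\gamma\beta R^{3/2})^{1/2}\int(h_0h_1h_2)^{1/2}\lesssim K^C(\gamma\beta LR^{3/2})^{1/2}\mathcal E(f).
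\end{align*}
The geometric mean of the two bounds, with weights $\frac13$ and $\frac23$, is
$$
I_j\lesssim K^C(\gamma\omega\beta L)^{1/3}R^{1/2}\mathcal E(f).
$$
Substituting this in \eqref{eq:Ij} proves \eqref{eq:broadgoal}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:broad}}
Normalize $\|f\|_2=1$ and discard the wave packets outside $\T_Z(N)$. We may assume that $R\ge N^6$, since otherwise the bound $|Ef_\sigma|\lesssim1$ suffices. For a ball $b$ in the definition of the broad norm, put
$$
h(b)=\min_\ell\ \max_\sigma\ \sup_b|Ef_\sigma|,
$$
where $\sigma$ runs over the caps at angle greater than $K_0^{-1}$ from the line $\ell$. We must bound $\sum_b\mu(b)h(b)^{12/5}$. The balls with $\mu(b)\le R^{-10}$ or $h(b)\le R^{-10}$ contribute $O(1)$. At the cost of a factor $\log R$, we keep among the others only those with $h(b)\sim h$ for a single dyadic $h$.

Let $\nu$ place mass $\mu(b)$ at the center of each remaining ball. The pair $(f,\nu)$ is admissible, and (a) holds with $\gamma\lesssim1$. Choose a line $\ell_1$ whose $R^{1/2}$-neighborhood has the largest possible $\nu$-mass, and let $\nu_1$ be the restriction of $\nu$ to that neighborhood. Repeat with $\nu-\nu_1$, and continue until nothing is left. The masses $\|\nu_i\|$ are nonincreasing and lie between $R^{-10}$ and $O(R^3)$.

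For a dyadic $\omega$, let $\nu^\omega$ be the sum of the $\nu_i$ with $\omega/2<\|\nu_i\|\le\omega$. This sum has at most $2\|\nu\|/\omega$ terms. By the maximal choice of its first term, the $R^{1/2}$-neighborhood of any line has $\nu^\omega$-mass at most $\omega$. Thus $\nu^\omega(T)\lesssim K^3\omega$ for every $T$.

Let $\nu^{\omega,\sigma}$ consist of those terms of $\nu^\omega$ whose line is at angle greater than $K_0^{-1}$ from $G(\sigma)$. For a ball whose center carries mass of $\nu_i$, take $\ell=\ell_i$ in the definition of $h(b)$. With Bernstein's inequality and $\nu(B)\lesssim K^6$, this gives
$$
h^2\|\nu\|\lesssim\sum_{\omega,\sigma}\int\sup_{B(z,K_0^2)}|Ef_\sigma|^2\,d\nu^{\omega,\sigma}(z)\lesssim K^2\sum_{\omega,\sigma}S_1(f_\sigma,\nu^{\omega,\sigma}).
$$
Lemma \ref{lem:cover} applies to each of these $O(\log R)$ terms, with $\beta\lesssim R^{3/2}$ and $L\le2\|\nu\|/\omega$. The parameter $\omega$ cancels, and we get
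$$
h^2\|\nu\|\lessapprox N^CR^{1/4}\|\nu\|^{1/6}.
$$
Hence $h\|\nu\|^{5/12}\lessapprox N^CR^{1/8}$, which is the required estimate. \qed

\section{Polynomial Partitioning}\label{sec:poly}

We use two results of Du and Li, specialized to three space dimensions. They rest on the method of Guth \cite{Gu18}. For a given $\eps>0$, their argument fixes a large $\bar A$ and small parameters $\delta\ll\delta_3\ll\eps$. Write $\Theta_A=R^{\delta(\log\bar A-\log A)}$ for $1\le A\le\bar A$.

\begin{prop}[{\cite[Proposition 4.1]{DL24}}, with $n=m=3$]\label{prop:DL}
If $Z$ has bounded degree, $f$ is $R^{\delta_3}$-tangent to $Z$, and $\mu$ is three-dimensional, then
$$
\|Ef\|_{BL_A^3(\mu)}\lesssim R^{3\eps}\,\Theta_A\,R^{-1/12}\|f\|_2 .
$$
\end{prop}

\begin{lem}[{\cite[Lemma 2.1]{DL24}}]\label{lem:DL}
Let $p\ge\frac83$. Suppose that for each $\eps>0$ there is $A$ such that $\|Ef\|_{BL^p_A(\mu)}\le C_{K_0,\eps}R^\eps\|f\|_2$ for all $K_0$, $R$, $f$ and three-dimensional $\mu$. Then $\|Ef\|_{L^p(\mu)}\lessapprox\|f\|_2$ for all such $\mu$.
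\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:euclid}]
Let $p=\frac{30}{11}$. We prove
\begin{equation}\label{eq:ind}
\|Ef\|_{BL^p_A(\mu)}\le C_{K_0,\eps}R^{4\eps}\,\Theta_A\|f\|_2
\end{equation}
by the induction on $R$ and $A$ in \cite[Sections 4.1--4.3]{DL24}, in the top dimension $m=4$. Only the tangential sub-case changes.

\emph{Cellular case.} A partition of degree $D$ and the induction hypothesis bound the $p$th power of the left side of \eqref{eq:ind} by $CD^{4-3p/2}$ times the $p$th power of the right side. This closes the induction because $p>\frac83$.

\emph{Algebraic case.} Here the broad norm is concentrated near a hypersurface of bounded degree. One covers $B_R$ by balls $B_j$ of radius $\rho=R^{1-O(\delta_3)}$. The wave packets that matter in $B_j$ split into a transverse part $f_{j,\rm trans}$ and a part $f_{j,\rm tang}$ that is $\rho^{\delta_3}$-tangent to the hypersurface at scale $\rho$. Both are measured in $BL^p_{A/2}$. The transverse parts satisfy $\sum_j\|f_{j,\rm trans}\|_2^2\lesssim\|f\|_2^2$, and for $m=4$ the induction hypothesis at scale $\rho$ handles them for every $p\ge2$.

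For the tangential parts, note that
$$
\frac{11}{30}=\frac35\cdot\frac13+\frac25\cdot\frac5{12},\qquad\frac35\cdot\Big(-\frac1{12}\Big)+\frac25\cdot\frac18=0 .
$$
Apply H\"older's inequality for broad norms \cite[Lemma 4.2]{Gu18}, followed by Propositions \ref{prop:DL} and \ref{prop:broad} at scale $\rho$. On $B_j$ this gives
$$
\|Ef_{j,\rm tang}\|_{BL^p_{A/2}}\lesssim\|Ef_{j,\rm tang}\|_{BL^3_{A/4}}^{3/5}\|Ef_{j,\rm tang}\|_{BL^{12/5}_{A/4}}^{2/5}\lesssim R^{3\eps+O(\delta_3)}\,\Theta_A\|f\|_2 .
$$
There are $R^{O(\delta_3)}$ balls $B_j$, and $\delta_3\ll\eps$. This proves \eqref{eq:ind}.

Take $A=\bar A$. Lemma \ref{lem:DL} gives $\|Ef\|_{L^p(\mu)}\lessapprox\|f\|_2$. A union of unit cubes in $\R^4$ with at most one cube above each unit cube of $\R^3$ carries a three-dimensional measure comparable to Lebesgue measure. So \eqref{eq:euclid} follows by the locally constant property, as in \cite{DZ19,DL24}.
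\end{proof}

\section{Convergence for General Operators}\label{sec:suff}

In this section we prove Theorem \ref{thm:suff}. Write $p=p_n$. Decompose $f=\sum_\lambda f_\lambda$ over dyadic $\lambda\ge1$, where $f_\lambda$ is the spectral projection to $\lambda^2\le1+|H|<4\lambda^2$. Fix $\lambda$, normalize $\|f_\lambda\|_2=1$, and let $u=e^{-itH}f_\lambda$. This is a smooth function of $t$ with values in the domain of $H$.

Every $g$ in the domain of $H$ satisfies $-\Delta g+Vg=Hg$ in the sense of distributions. Hence $g\in H^2_{\rm loc}(\Omega)$, and $u$ is continuous in $(x,t)$ because $n\le3$. Integration by parts against $\chi_1^2\bar g$ gives
$$
\|\chi_1\nabla g\|_2^2\lesssim\|g\|_2\|Hg\|_2+\|g\|_2^2
$$
for each real $\chi_1\in C_c^\infty(\Omega)$. Choose $\chi\in C_c^\infty(\Omega)$ equal to $1$ on $\Omega'$, and regard $v=\chi u$ as a function on $\R^n\times\R$. Then
$$
(i\partial_t+\Delta)v=F:=\chi Vu+2\nabla\chi\cdot\nabla u+(\Delta\chi)u,
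$$
and, uniformly in $t$,
\begin{equation}\label{eq:vF}
\|v(t)\|_2\lesssim1,\qquad\|\nabla v(t)\|_2+\|F(t)\|_2\lesssim\lambda .
\end{equation}

Let $P_\lambda$ be the Fourier projection to $|\xi|\le\lambda$. For dyadic $\kappa>\lambda$, let $P_\kappa$ be the projection to $\kappa/2<|\xi|\le\kappa$. By \eqref{eq:vF}, $\|P_\kappa v(t)\|_2\lesssim\lambda/\kappa$ for all $\kappa\ge\lambda$. Rescaling \eqref{eq:euclid} with $R=\kappa$ gives
$$
\Big\|\sup_{0\le t\le1/\kappa}|e^{it\Delta}P_\kappa g|\Big\|_{L^p(\Omega')}\lesssim\kappa^{\frac n2-\frac np+\eps}\|P_\kappa g\|_2 .
$$
On an interval $I=[a,a+1/\kappa]$, Duhamel's formula and Minkowski's inequality now yield
$$
\Big\|\sup_I|P_\kappa v|\Big\|_{L^p(\Omega')}\lesssim\kappa^{\frac n2-\frac np+\eps}\Big(\|P_\kappa v(a)\|_2+\int_I\|F(t)\|_2\,dt\Big)\lesssim\kappa^{\frac n2-\frac np+\eps}\,\frac\lambda\kappa .
$$
Summing $p$th powers over $\kappa$ such intervals costs $\kappa^{1/p}$. By \eqref{eq:exponents}, and since $s_n<1$,
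$$
\Big\|\sup_{0\le t\le1}|u|\Big\|_{L^p(\Omega')}\lesssim\sum_{\kappa\ge\lambda}\kappa^{s_n+\eps}\,\frac\lambda\kappa\lesssim\lambda^{s_n+\eps}.
$$
The same bound holds on every time interval of length one. If $f\in\cH^s$ with $s>s_n$, it follows that for almost every $x$ the series $\sum_\lambda e^{-itH}f_\lambda(x)$ converges locally uniformly in $t$. Its sum is continuous in $t$, equals $f(x)$ at $t=0$, and satisfies \eqref{eq:suff}. \qed

\section{Optimality}\label{sec:nec}

For a smooth real function $q$ on $\R$, put $W_q=q'+q^2$. For $g\in C_c^\infty(\R)$,
$$
\int|g'|^2+W_q|g|^2=\int|g'-qg|^2 .
$$
So every operator $-\Delta+\sum_iW_{q_i}(x_i)$ is nonnegative on $C_c^\infty(\R^n)$. It is also essentially self-adjoint there. Indeed, by the Povzner--Wienholtz theorem (see \cite{Si78}), this holds for every Schr\"odinger operator with a continuous potential that is bounded below on $C_c^\infty(\R^n)$. Our potential will have this form.

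\subsection{Prescribing eigenvalues}
We use the following case of the Gel'fand--Levitan theorem \cite{GL51,LG64}. Let $d\rho_0=\frac2\pi d\xi$ on $[0,\infty)$. Let $\rho\ge\frac12\rho_0$ be a measure such that $\rho-\rho_0$ has finite variation and
$$
\Phi(x)=\int\cos\xi x\,d(\rho-\rho_0)(\xi)
$$
is smooth. Put $\Phi(x,y)=\frac12(\Phi(x+y)+\Phi(x-y))$. Then the equation
\begin{equation}\label{eq:GL}
\mathcal K(x,y)+\Phi(x,y)+\int_0^x\mathcal K(x,z)\Phi(z,y)\,dz=0,\qquad0\le y\le x,
\end{equation}
has a unique solution for each $x$, and $W(x)=2\frac d{dx}\mathcal K(x,x)$ is smooth and real. The functions
$$
\phi_\xi(x)=\cos\xi x+\int_0^x\mathcal K(x,z)\cos\xi z\,dz
$$
solve $-\phi_\xi''+W\phi_\xi=\xi^2\phi_\xi$. For $g\in L^2(0,\infty)$ with bounded support,
\begin{equation}\label{eq:parseval}
\int_0^\infty|g|^2=\int\Big|\int_0^\infty g\,\phi_\xi\Big|^2d\rho(\xi).
\end{equation}

\begin{lem}\label{lem:GL}
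Let $L\ge1$, and let $\Xi\subset[1,\infty)$ be finite and $\frac12$-separated. There are a smooth real function $q$ vanishing on $[-L,L]$ and solutions $\phi_\xi$ of $-\phi_\xi''+W_q\phi_\xi=\xi^2\phi_\xi$ on $\R$ such that
$$
\phi_\xi(x)=\cos\xi x\quad\text{for }|x|\le L,\qquad\Big\|\sum_{\xi\in\Xi}a_\xi\phi_\xi\Big\|_{L^2(\R)}^2\le C_L\sum_{\xi\in\Xi}|a_\xi|^2 .
$$
The constant $C_L$ does not depend on $\Xi$.
\end{lem}

\begin{proof}
Choose a real even $\chi\in C_c^\infty(\R)$ equal to $1$ on $[-2L,2L]$. With $\hat\chi(\eta)=\int\chi(x)e^{-ix\eta}dx$, put
$$
h(\eta)=\frac1{2\pi}\sum_{\xi\in\Xi}\big(\hat\chi(\eta-\xi)+\hat\chi(\eta+\xi)\big).
$$
Since $\Xi$ is separated, there is $m>0$ depending only on $L$ such that $m|h|\le1/\pi$. Define
$$
d\rho=\Big(\frac2\pi-mh(\eta)\Big)d\eta+m\sum_{\xi\in\Xi}\delta_\xi .
$$
Then $\rho\ge\frac12\rho_0$ and $\Phi(x)=m(1-\chi(x))\sum_{\xi\in\Xi}\cos\xi x$. This function is smooth and vanishes on $[-2L,2L]$. By \eqref{eq:GL}, $\mathcal K(x,y)=0$ for $x\le L$. So $W=0$ and $\phi_\xi(x)=\cos\xi x$ on $[0,L]$. Extend $W$ and all $\phi_\xi$ as even functions. From \eqref{eq:parseval},
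$$
m\sum_{\xi\in\Xi}\Big|\int_0^\infty g\,\phi_\xi\Big|^2\le\|g\|_2^2,
$$
and duality gives the stated inequality with $C_L=2/m$.

It remains to find $q$. By \eqref{eq:parseval}, for even $g\in C_c^\infty(\R)$,
$$
\int_\R|g'|^2+W|g|^2=2\int\xi^2\Big|\int_0^\infty g\,\phi_\xi\Big|^2d\rho(\xi)\ge0 .
$$
Suppose that $\phi_0$ had a first zero $x_0>0$. Then $\phi_01_{[-x_0,x_0]}$ would be an even $H^1$ function of zero energy. It would minimize the energy among even functions of compact support, and so solve the equation weakly. This is impossible, because its derivative jumps at $x_0$. Hence $\phi_0>0$, and $q=\phi_0'/\phi_0$ satisfies $W_q=W$ and vanishes on $[-L,L]$.
\end{proof}

\subsection{A periodic model}
Identify $Q=[-\pi,\pi)^n$ with the torus, and give it measure one. For sets of integers $A_1,\dots,A_n$ put $M_i=\#A_i$, $M=M_1\cdots M_n$, and
$$
g(x,\tau)=\prod_{i=1}^nM_i^{-1/2}\sum_{k\in A_i}e^{i(kx_i-k^2\tau)}.
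$$
Given $d\in Q$ and an integer $j$, define
\begin{equation}\label{eq:model}
v_{j,\tau}(x)=\prod_{i=1}^nM_i^{-1/2}\sum_{k\in A_i}e^{-i(jkd_i+k^2\tau)}\cos kx_i=2^{-n}\sum_{\varsigma}g(\varsigma x-jd,\tau),
\end{equation}
where $\varsigma$ runs over the $2^n$ changes of signs of the coordinates.

\begin{lem}\label{lem:model}
Along a sequence $\lambda\to\infty$ there are sets $A_i\subset\Z\cap[\lambda,2\lambda]$, finite sets $\mathcal T\subset[0,1/\lambda]$, integers $J$ and points $d\in Q$ such that
$$
M=\lambda^{2s_n-o(1)},\qquad J=o(\lambda),\qquad J\,\#\mathcal T\lesssim M,
$$
and
$$
\max_{1\le j\le J,\ \tau\in\mathcal T}|v_{j,\tau}|\ge2^{-n-2}M^{1/2}
$$
on a subset of $Q$ of measure at least $\frac14$.
\end{lem}

\begin{proof}
We first choose times $\tau_a$ and disjoint sets $F_a\subset Q$ such that
\begin{equation}\label{eq:Fa}
|F_a|\sim M^{-1},\qquad|g(\cdot,\tau_a)|\ge\tfrac12M^{1/2}\ \text{ on }F_a .
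\end{equation}
We then put $\mathcal T=\{\tau_a\}$, $F=\bigcup_aF_a$ and $J=\lfloor1/|F|\rfloor$, so that $J\,\#\mathcal T\sim M$. Let $c$ be a small absolute constant, and write $[w]=\{0,\dots,w-1\}$. If $w^2\tau\lesssim c$ and $|x_i-2\lambda\tau|\le c/w$, then the phases $kx_i-k^2\tau$ with $k\in\lambda+[w]$ agree up to $O(c)$.

For $n=1$, take $w=\lfloor\lambda/\log\lambda\rfloor$, $A_1=\lambda+[w]$, the single time $0$, and $F_0=[-c/w,c/w]$. Then $J\sim M=w$.

For $n=2$, let $P$ be a large integer, and take
$$
b=\lfloor P/\log P\rfloor,\qquad w=bP,\qquad\lambda=bP^2,\qquad A_1=A_2=\lambda+[w].
$$
Put $\tau_a=a/(\lambda w)$ for integers $0\le a\le cP$, and define $F_a$ by $|x_i-2a/w|\le c/w$ for $i=1,2$. These sets are disjoint and satisfy \eqref{eq:Fa}. We have $M=b^2P^2=\lambda^{4/3-o(1)}$ and $J\sim b^2P=o(\lambda)$.

For $n=3$ we use a localized form of the example in \cite{DKWZ20}, which builds on \cite{Bo16,LR19}. Let $P$ be large and odd, and take
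$$
b=\lfloor P^{3/2}/\log P\rfloor,\qquad w=bP^3,\qquad D=bP^5,\qquad\lambda=bP^6,\qquad\kappa=\lambda+D/P,
$$
$$
A_1=A_2=\lambda+[w],\qquad A_3=\kappa+D[P]+[b].
$$
Put $\tau_a=2\pi a/D^2$ for integers $0\le a\le cP^4$, so that $w^2\tau_a=\lambda b\tau_a\lesssim c$. Define $F_a$ by $|x_i-2\lambda\tau_a|\le c/w$ for $i=1,2$, together with
$$
x_3-2\kappa\tau_a\in\Big\{\frac{2\pi m}D+y:\ m\in\Z,\ |m|\le\frac{cD}b,\ |y|\le\frac c\lambda\Big\}.
$$
For $k=\kappa+Dh+l\in A_3$, the phase differs from that of $\kappa$ by
$$
(Dh+l)(x_3-2\kappa\tau_a)-(Dh+l)^2\tau_a,
$$
which is $O(c)$ modulo $2\pi$ on $F_a$. Also $|F_a|\sim w^{-2}(bP)^{-1}=M^{-1}$. So \eqref{eq:Fa} holds.

On $F_a$ the coordinate $x_3$ is within $c/\lambda$ of $\frac{2\pi}\lambda(2a+P\Z)$. Thus $F_a$ and $F_{a'}$ are disjoint unless $P$ divides $a-a'$. If it does and $a\ne a'$, then $4\pi/w\le2\lambda|\tau_a-\tau_{a'}|\le1$, and the first coordinate separates them. Finally, $M=b^3P^7=\lambda^{23/15-o(1)}$ and $J\sim b^3P^3=o(\lambda)$.

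In all three cases $\min_iM_i\to\infty$. Now choose $d$ uniformly at random. Every nonzero integer multiple of $d$ is uniformly distributed, and $\frac12\le J|F|\le1$. Therefore
$$
\mathbb E\Big|\bigcup_{j=1}^J(F+jd)\Big|\ge J|F|-\tfrac12J^2|F|^2\ge\tfrac38 .
$$
If $\varsigma$ changes the sign of the $i$th coordinate, then that coordinate of $\varsigma(y+jd)-jd$ is uniformly distributed for each fixed $y$. Hence
$$
\mathbb E|g(\varsigma(y+jd)-jd,\tau_a)|^2\le M/M_i .
$$
Remove from each $F_a+jd$ the points at which $\sum_{\varsigma\ne{\rm id}}|g(\varsigma x-jd,\tau_a)|>\frac14M^{1/2}$. By Chebyshev's inequality, the expected total measure removed is $O(1/\min_iM_i)$. So for some $d$ the remaining sets cover measure at least $\frac14$. On them the asserted lower bound follows from \eqref{eq:model} and \eqref{eq:Fa}.
\end{proof}

\subsection{Realizing the model}
Fix a small absolute constant $c_0>0$, and let $L\ge\pi$. Take $\lambda$ and the other data from Lemma \ref{lem:model}, and put $t_*=\pi/(c_0\lambda)$. For $k\in A_i$, the quantity $t_*\xi^2$ increases by at least $2\pi$ as $\xi$ runs over $[k,k+c_0]$. So we can choose
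$$
\xi_{i,k}\in[k,k+c_0]\qquad\text{with}\qquad t_*\xi_{i,k}^2\equiv kd_i\pmod{2\pi}.
$$
Apply Lemma \ref{lem:GL} to $\{\xi_{i,k}:k\in A_i\}$ for each $i$. This gives functions $q_i$ and eigenfunctions $\phi_{i,k}$. Let $H'$ be the closure of $-\Delta+\sum_iW_{q_i}(x_i)$, and set
\begin{equation}\label{eq:u}
u(x,t)=\prod_{i=1}^nM_i^{-1/2}\sum_{k\in A_i}e^{-it\xi_{i,k}^2}\phi_{i,k}(x_i).
\end{equation}
The products $\prod_i\phi_{i,k_i}(x_i)$ are square integrable solutions of the eigenvalue equation. By essential self-adjointness they are eigenfunctions of $H'$. Thus $i\partial_tu=H'u$, and Lemma \ref{lem:GL} gives
\begin{equation}\label{eq:unorm}
\|u(t)\|_2\le C_L,\qquad\|H'u(t)\|_2\le C_L\lambda^2 .
\end{equation}

At $t=jt_*+\tau$ with $\tau\in\mathcal T$, we have $e^{-it\xi_{i,k}^2}=e^{-i(jkd_i+k^2\tau)}+O(c_0)$. Moreover, if $|\xi_k-k|\le c_0$ for all $k$, then
$$
\sum_ka_k(e^{\pm i\xi_kx}-e^{\pm ikx})=\sum_{m\ge1}\frac{(\pm ix)^m}{m!}\sum_ka_k(\xi_k-k)^me^{\pm ikx},
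$$
which has norm $O(c_0)\|a\|_{\ell^2}$ in $L^2(-\pi,\pi)$. Comparing \eqref{eq:u} with \eqref{eq:model} one factor at a time, we obtain
\begin{equation}\label{eq:close}
\|u(jt_*+\tau)-v_{j,\tau}\|_{L^2(Q)}\le Cc_0,\qquad1\le j\le J,\ \tau\in\mathcal T,
\end{equation}
with an absolute constant $C$. All these times lie in $(0,(J+1)t_*]$, and $(J+1)t_*\to0$ as $\lambda\to\infty$.

\subsection{Proof of Theorem \ref{thm:nec}}
We build $V=\sum_iW_{q_i^\infty}(x_i)$ in stages. Before stage $m$ we have smooth functions $q_i^{m-1}$ supported in $(-L_m,L_m)$, starting from $q_i^0=0$ and $L_1=\pi$. The potential $V^{m-1}=\sum_iW_{q_i^{m-1}}(x_i)$ is bounded. Constants $C_m$ may depend on these data, but not on $\lambda$.

Carry out the construction above with $L=L_m$ and a large $\lambda=\lambda_m$, specified below. Replace each of the finitely many product eigenfunctions in $u$ by a close approximation from $C_c^\infty(\R^n)$ in the graph norm of $H'$. We obtain a function $\tilde u$, supported for all $t$ in one cube $(-\Lambda,\Lambda)^n$, such that
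$$
\|\tilde u(t)-u(t)\|_2+\|H'(\tilde u(t)-u(t))\|_2+\|(i\partial_t-H')\tilde u(t)\|_2\le\lambda^{-1}.
$$
Multiply each $q_i$ by a smooth compactly supported cutoff equal to $1$ on $[-\Lambda,\Lambda]$, and add the result to $q_i^{m-1}$. This defines $q_i^m$. Choose $L_{m+1}>\max(L_m+1,\Lambda)$ so that $q_i^m$ is supported in $(-L_{m+1},L_{m+1})$.

The functions added at different stages have disjoint supports that tend to infinity. So $q_i^\infty=\lim_mq_i^m$ is smooth, and $H=-\Delta+V$ is nonnegative and essentially self-adjoint. Whatever is done at the later stages, we have $H\tilde u=H'\tilde u+V^{m-1}\tilde u$. Put $f_m=\tilde u(0)$. By \eqref{eq:unorm} and interpolation,
\begin{equation}\label{eq:fm}
\|f_m\|_{\cH^s}\le C_m\lambda^s,\qquad0\le s\le1 .
\end{equation}
Also $\|(i\partial_t-H)\tilde u\|_2\le C_m$, so Duhamel's formula gives
$$
\|e^{-itH}f_m-u(t)\|_2\le C_mt+\lambda^{-1}.
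$$

Choose $\lambda$ so large that this bound is at most $c_0$ for $t\le(J+1)t_*$, that $(J+1)t_*\le1/m$, and that $M^{1/2}\ge mC_m\lambda^{s_n-1/m}$. By \eqref{eq:close},
$$
\|e^{-i(jt_*+\tau)H}f_m-v_{j,\tau}\|_{L^2(Q)}\lesssim c_0 .
$$
For each pair $(j,\tau)$, this difference exceeds $2^{-n-3}M^{1/2}$ in absolute value on a set of measure $O(c_0^2/M)$. There are $O(M)$ pairs. If $c_0$ was chosen small enough, the union of these sets has measure at most $\frac18$. By Lemma \ref{lem:model},
\begin{equation}\label{eq:large}
\Big|\Big\{x\in Q:\max_{j,\tau}|e^{-i(jt_*+\tau)H}f_m(x)|\ge2^{-n-3}M^{1/2}\Big\}\Big|\ge\frac18 .
\end{equation}

Arrange the times used at all stages in one sequence $t_l\to0$. It suffices to treat $0\le s<s_n$. By \eqref{eq:fm} and the choice of $\lambda_m$, the ratio of $M^{1/2}$ to $\|f_m\|_{\cH^s}$ tends to infinity with $m$. Suppose that $\sup_l|e^{-it_lH}f|$ were finite almost everywhere on $Q$ for every $f\in\cH^s$. Banach's continuity principle \cite[Chapter 1]{Ga70} would give
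$$
\sup_{\|f\|_{\cH^s}\le1}\Big|\Big\{x\in Q:\sup_l|e^{-it_lH}f(x)|>y\Big\}\Big|\to0\qquad\text{as }y\to\infty .
$$
This contradicts \eqref{eq:large}. So for some $f\in\cH^s$ the supremum is infinite on a set of positive measure. Each $e^{-it_lH}f$ is finite almost everywhere, so the upper limit is infinite almost everywhere on that set. \qed

\begin{thebibliography}{DKWZ20}

\bibitem[BD91]{BD91} M. Ben-Artzi and A. Devinatz, \emph{Local smoothing and convergence properties of Schr\"odinger type equations}, J. Funct. Anal. 101 (1991).

\bibitem[Bo16]{Bo16} J. Bourgain, \emph{A note on the Schr\"odinger maximal function}, J. Anal. Math. 130 (2016).

\bibitem[BD15]{BD15} J. Bourgain and C. Demeter, \emph{The proof of the $l^2$ decoupling conjecture}, Ann. of Math. 182 (2015).

\bibitem[BG11]{BG11} J. Bourgain and L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. 21 (2011).

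\bibitem[BGT04]{BGT04} N. Burq, P. G\'erard and N. Tzvetkov, \emph{Strichartz inequalities and the nonlinear Schr\"odinger equation on compact manifolds}, Amer. J. Math. 126 (2004).

\bibitem[CV13]{CV13} A. Carbery and S. I. Valdimarsson, \emph{The endpoint multilinear Kakeya theorem via the Borsuk--Ulam theorem}, J. Funct. Anal. 264 (2013).

\bibitem[Ca80]{Ca80} L. Carleson, \emph{Some analytic problems related to statistical mechanics}, Euclidean Harmonic Analysis, Lecture Notes in Math. 779, Springer, 1980.

\bibitem[Ch19]{Ch19} B. Choi, \emph{Small time behavior and summability for the Schr\"odinger equation}, arXiv:1907.11966.

\bibitem[Co83]{Co83} M. Cowling, \emph{Pointwise behavior of solutions to Schr\"odinger equations}, Harmonic Analysis (Cortona, 1982), Lecture Notes in Math. 992, Springer, 1983.

\bibitem[DK82]{DK82} B. Dahlberg and C. Kenig, \emph{A note on the almost everywhere behavior of solutions to the Schr\"odinger equation}, Lecture Notes in Math. 908, Springer, 1982.

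\bibitem[DGL17]{DGL17} X. Du, L. Guth and X. Li, \emph{A sharp Schr\"odinger maximal estimate in $\R^2$}, Ann. of Math. 186 (2017).

\bibitem[DGLZ18]{DGLZ18} X. Du, L. Guth, X. Li and R. Zhang, \emph{Pointwise convergence of Schr\"odinger solutions and multilinear refined Strichartz estimates}, Forum Math. Sigma 6 (2018).

\bibitem[DKWZ20]{DKWZ20} X. Du, J. Kim, H. Wang and R. Zhang, \emph{Lower bounds for estimates of the Schr\"odinger maximal function}, Math. Res. Lett. 27 (2020).

\bibitem[DL24]{DL24} X. Du and J. Li, \emph{$L^p$ estimates of the maximal Schr\"odinger operator in $\R^n$}, arXiv preprint, 2024.

\bibitem[DORZ23]{DORZ23} X. Du, Y. Ou, K. Ren and R. Zhang, \emph{Weighted refined decoupling estimates and application to Falconer distance set problem}, arXiv preprint, 2023.

\bibitem[DZ19]{DZ19} X. Du and R. Zhang, \emph{Sharp $L^2$ estimates of the Schr\"odinger maximal function in higher dimensions}, Ann. of Math. 189 (2019).

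\bibitem[Ga70]{Ga70} A. Garsia, \emph{Topics in Almost Everywhere Convergence}, Markham, 1970.

\bibitem[GL51]{GL51} I. M. Gel'fand and B. M. Levitan, \emph{On the determination of a differential equation from its spectral function}, Izv. Akad. Nauk SSSR Ser. Mat. 15 (1951).

\bibitem[Gu10]{Gu10} L. Guth, \emph{The endpoint case of the Bennett--Carbery--Tao multilinear Kakeya conjecture}, Acta Math. 205 (2010).

\bibitem[Gu18]{Gu18} L. Guth, \emph{Restriction estimates using polynomial partitioning II}, Acta Math. 221 (2018).

\bibitem[GIOW20]{GIOW20} L. Guth, A. Iosevich, Y. Ou and H. Wang, \emph{On Falconer's distance set problem in the plane}, Invent. Math. 219 (2020).

\bibitem[KPV91]{KPV91} C. Kenig, G. Ponce and L. Vega, \emph{Oscillatory integrals and regularity of dispersive equations}, Indiana Univ. Math. J. 40 (1991).

\bibitem[LG64]{LG64} B. M. Levitan and M. G. Gasymov, \emph{Determination of a differential equation by two of its spectra}, Russian Math. Surveys 19 (1964).

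\bibitem[LR19]{LR19} R. Luc\`a and K. Rogers, \emph{A note on pointwise convergence for the Schr\"odinger equation}, Math. Proc. Cambridge Philos. Soc. 166 (2019).

\bibitem[OAI26]{OAI} OpenAI, \emph{Endpoint convergence for the planar Schr\"odinger equation} and \emph{Endpoint pointwise convergence for the Schr\"odinger equation in higher dimensions}, preprints, 2026, github.com/openai/math.

\bibitem[RV93]{RV93} A. Ruiz and L. Vega, \emph{On local regularity of Schr\"odinger equations}, Internat. Math. Res. Notices (1993).

\bibitem[Si78]{Si78} C. G. Simader, \emph{Essential self-adjointness of Schr\"odinger operators bounded from below}, Math. Z. 159 (1978).

\bibitem[ST10]{ST10} P. Sj\"ogren and J. L. Torrea, \emph{On the boundary convergence of solutions to the Hermite--Schr\"odinger equation}, Colloq. Math. 118 (2010).

\bibitem[WZ19]{WZ19} X. Wang and C. Zhang, \emph{Pointwise convergence of solutions to the Schr\"odinger equation on manifolds}, Canad. J. Math. 71 (2019).

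\bibitem[YZ04]{YZ04} K. Yajima and G. Zhang, \emph{Local smoothing property and Strichartz inequality for Schr\"odinger equations with potentials superquadratic at infinity}, J. Differential Equations 202 (2004).

\end{thebibliography}

\end{document}
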